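\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\L{{\bf L}}
\def\R{{\mathbb R}}
\def\D{{\cal D}}
\def\C{{\cal C}}
\def\ve{\varepsilon}
\def\tv{\mathop{\mathrm{Tot.Var.}}}
\def\step#1{\medskip\noindent{\bf #1.}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]

\begin{document}
\title{\bf Uniqueness and Non-Uniqueness for Hyperbolic Conservation Laws Beyond Small Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bressan and De Lellis proved that Liu-admissible solutions of a strictly hyperbolic system are unique if their total variation is small at all times. We prove uniqueness for solutions with arbitrarily large total variation, provided that the variation does not concentrate at any point. We then show that this proviso cannot be removed. For a smooth $3\times3$ system with a uniformly convex entropy, we find arbitrarily small Riemann data with uncountably many solutions. These are piecewise constant, have small amplitude and bounded variation, and satisfy both the Liu condition and the entropy inequality.
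\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{cp}
u_t+f(u)_x=0,\qquad u(0,x)=\bar u(x),
\end{equation}
where $f:\R^n\to\R^n$ is smooth and $Df(u)$ has $n$ distinct real eigenvalues for every $u$. We fix a compact set $K\subset\R^n$ and write $\tv\{v;I\}=|Dv|(I)$. For open $I$, this quantity is lower semicontinuous under $\L^1_{loc}$ convergence.

The vanishing viscosity theory of Bianchini and Bressan \cite[Theorem 1 and Sections 12--14]{BiB} (see also \cite{Bi}) provides constants $\delta_1>0$, $L\ge1$, $\Lambda>0$, a closed ball $B\supset K$, and a semigroup $S$ that commutes with translations. Its domain $\D$ consists of $B$-valued functions with small variation, and contains every $K$-valued function with variation $\le\delta_1$. For an interval $I=\,]a,b[\,$, set
\[
I^{(t)}\doteq\,]a+\Lambda t,\ b-\Lambda t[\,.
\]
We use the following properties.
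\begin{itemize}
\item[{\bf (S1)}] Trajectories are weak solutions, and $\|S_tv-S_sv\|_{\L^1}\le L|t-s|$.
\item[{\bf (S2)}] $\|S_tv-S_tv'\|_{\L^1(I^{(t)})}\le L\|v-v'\|_{\L^1(I)}$ for all $v,v'\in\D$.
\item[{\bf (S3)}] A single Liu-admissible shock of size $\le\delta_1$, joining two states of $K$, is a trajectory.
\end{itemize}
We take $\Lambda$ larger than the Lipschitz constant of $f$ on $B$. Applying {\bf (S2)} to $v$ and its translates gives
\begin{equation}\label{tvloc}
\tv\{S_tv;I^{(t)}\}\le L\,\tv\{v;I\}.
\end{equation}

Criteria under which a weak solution equals $S_t\bar u$ were first found in \cite{BG,BLF,BL}, and involved extra regularity assumptions. These were removed by Bressan and Guerra \cite{BGu} in the presence of a convex entropy, and by Bressan and De Lellis \cite{BDL} in general. According to \cite{BDL}, a Liu-admissible solution is a semigroup trajectory provided that $u(t)\in\D$ for every $t$. As noted in \cite{CGM}, the same proof works on a larger domain whenever a semigroup is available there. In either form, the hypothesis is an a priori restriction on the unknown solution. It is natural to ask whether it is needed: if $\bar u\in\D$, is $S_t\bar u$ the only admissible solution with small amplitude and bounded variation?

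We shall replace the hypothesis by a pointwise condition, and then show that without this condition the answer is negative. Our setting is the following.
\begin{itemize}
\item[{\bf (A1)}] {\bf (Weak solution)} {\it The function $u:[0,T]\times\R\to K$ solves (\ref{cp}) in the sense of distributions, $t\mapsto u(t)$ is continuous in $\L^1_{loc}$, and}
\[
\liminf_{t\to\tau+}\tv\{u(t);\R\}<\infty\qquad\hbox{\it for every }\tau\in[0,T[\,.
\]
\end{itemize}
In particular $u(\tau)\in BV$ for $\tau<T$. A point $(\tau,\xi)$ is an {\it approximate jump} if, as $h\to0+$, the functions $u(\tau+ht,\xi+hx)$ converge in $\L^1_{loc}(\R^2)$ to
\begin{equation}\label{U}
U(t,x)=\begin{cases}u^-& x<\lambda t,\\ u^+& x>\lambda t,\end{cases}
\end{equation}
with $u^+\ne u^-$. The Rankine--Hugoniot equations then hold. For a small jump, $u^+=H_i(\bar\sigma)$ lies on one of the shock curves $\sigma\mapsto H_i(\sigma)$ through $u^-=H_i(0)$. Let $\lambda_i(\sigma)$ be the shock speed along this curve.
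\begin{itemize}
\item[{\bf (A2)}] {\bf (Liu condition \cite{Liu})} {\it At each approximate jump of size $\le\delta_1$ one has $\lambda_i(\theta\bar\sigma)\ge\lambda_i(\bar\sigma)$ for all $\theta\in[0,1]$.}
\item[{\bf (A3)}] {\bf (No concentration)} {\it Set $\delta_0\doteq\delta_1/(L+1)$. At each point $(\tau,\xi)\in[0,T[\,\times\R$ one has $|u(\tau,\xi+)-u(\tau,\xi-)|<\delta_0$ and}
\begin{equation}\label{conc}
\liminf_{h\to0+}\ \tv\big\{u(\tau+h);\ ]\xi-2\Lambda h,\ \xi+2\Lambda h[\,\big\}<\delta_0 .
\end{equation}
\end{itemize}

\begin{theorem}\label{t1}
For every initial datum $\bar u$, at most one function satisfies {\bf (A1)}--{\bf (A3)}. If $\bar u\in\D$, such a function equals $S_t\bar u$.
\end{theorem}

If the variation of $u(t)$ stays below a constant smaller than $\delta_0$, then {\bf (A3)} is automatic and we recover the theorem of \cite{BDL}. In general, the variation and the amplitude of $u$ may be large. Smallness is required only on shrinking intervals, along one sequence of times which may depend on the point. By (\ref{tvloc}), when $\tv\{\bar u;\R\}<\delta_0/L$, condition {\bf (A3)} is necessary as well as sufficient for a solution satisfying {\bf (A1)}--{\bf (A2)} to be $S_t\bar u$. The proof uses only {\bf (S1)}--{\bf (S3)} and $f\in\C^2$.

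Our second result shows that the failure of (\ref{conc}) at a single point can destroy uniqueness.

\begin{theorem}\label{t2}
For every $n\ge3$ there is a strictly hyperbolic system with flux $f\in\C^\infty(\R^n;\R^n)$ and a uniformly convex entropy $\eta$, with entropy flux $q$, that has the following property. For every small $\delta>0$ there is a Riemann datum for which (\ref{cp}) has uncountably many weak solutions on $[0,\infty[\,\times\R$ such that:
\begin{itemize}
\item[(i)] $u$ takes finitely many values, all with $|u|<\delta$. Each $u(t)$ is piecewise constant, with a number of jumps bounded independently of $t$. In particular, $\sup_t\tv\{u(t);\R\}<\infty$.
\item[(ii)] Every shock satisfies the Liu condition, and $\eta(u)_t+q(u)_x\le0$.
\item[(iii)] Condition {\bf (A3)}, with $K$ the closed unit ball, holds at every point except the origin.
\end{itemize}
\end{theorem}

For genuinely nonlinear $2\times2$ systems, Chen, Krupa and Vasseur \cite{CKV} proved that small $BV$ solutions are unique among bounded entropy solutions with strong traces. See \cite{CFK} for the Euler equations, and \cite{BMV,ChFK} for data with unbounded variation. The solutions in Theorem~\ref{t2} have strong traces, so no such principle holds for general systems of three equations. Earlier examples of non-uniqueness are of a different nature. Sever \cite{Sev} found distinct self-similar solutions for large data. The continuous solutions of Chen, Vasseur and Yu \cite{CVY} are obtained by convex integration, without an entropy inequality. Krupa \cite{K} recently constructed non-unique entropy solutions of a $p$-system, which lack strong traces and hence are not $BV$.

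In our example, a standing sound wave is trapped between two stacks of stationary jumps. The energy that leaks out is restored at a central jump. This time-periodic pattern is then bent into a narrow sector, where it reproduces itself under a dilation. Resonant reflection of sound by a periodic medium is classical, see \cite{MR}. Self-reproducing patterns of reflected waves were used by Jenssen \cite{J} to produce blow-up. The idea of fitting the flux to prescribed states appears in \cite{CDK,K}.

The example leaves three cases open: $2\times2$ systems without genuine nonlinearity; systems with $n\ge3$ whose fields are all genuinely nonlinear or linearly degenerate; and solutions whose amplitude is small depending on a given bound for the variation.

\section{Proof of the uniqueness theorem}

Let $u$ satisfy {\bf (A1)}--{\bf (A3)}. If $v$ is $K$-valued and $\tv\{v;I\}\le\delta_1$, we call $E_Iv\in\D$ the function obtained by extending $v|_I$ with its limits at the endpoints of $I$.

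\step1 We first need a local version of the theorem of \cite{BDL}.
\begin{itemize}
\item[{\bf (L1)}] {\it Let $I$ be a bounded interval. If $\tv\{u(t);I^{(t-t_0)}\}\le\delta_1$ for all $t\in[t_0,t_1]$, then $u(t)=S_{t-t_0}E_Iu(t_0)$ on $I^{(t-t_0)}$ for these $t$.}
\end{itemize}
Its proof takes steps {\bf 1}--{\bf 3} and follows \cite{B95,BGu,BDL}. The covering of the jump set by Lipschitz graphs, used in \cite{BDL}, is replaced by a semicontinuity argument.

Take $t_0=0$ and set $\tilde u(t)=E_{I^{(t)}}u(t)$. By the equation, $u$ is a $BV$ function on the trapezoid $\{0<t<t_1,\ x\in I^{(t)}\}$, and
\begin{equation}\label{lip}
\|u(t)-u(s)\|_{\L^1(I^{(t)})}\le\Lambda\delta_1(t-s)\qquad\hbox{for }s<t.
\end{equation}
It is enough to show that, for a.e.\ $\tau$ and every $[\alpha,\beta]\subset I^{(\tau)}$,
\begin{equation}\label{oh}
\|u(\tau+h)-S_h\tilde u(\tau)\|_{\L^1([\alpha,\beta])}=o(h)\qquad\hbox{as }h\to0+.
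\end{equation}
Indeed, fix $t$ and $\rho>0$, and let $e(s)=\|S_{t-s}\tilde u(s)-u(t)\|_{\L^1(I^{(t+\rho)})}$ for $s\in[0,t]$. By {\bf (S2)},
\[
|e(s+h)-e(s)|\le L\|u(s+h)-S_h\tilde u(s)\|_{\L^1(I^{(s+h+\rho)})}.
\]
Thus $e$ is Lipschitz by (\ref{lip}) and {\bf (S1)}, and $e'=0$ a.e.\ by (\ref{oh}). Hence $e(0)=e(t)=0$, and we let $\rho\to0$.

\step2 Almost every $\tau$ has the following two properties. First, by the structure theorem for $BV$ functions \cite[Theorem 3.78]{AFP}, each $(\tau,\xi)$ with $\xi\in I^{(\tau)}$ is an approximate jump or a point of approximate continuity. (The Rankine--Hugoniot equations exclude horizontal jump lines and give $|\lambda|<\Lambda$.) Second, $\tau$ is a Lebesgue point of each of the bounded functions
\[
V_{cd}(t)=\tv\{u(t);\,]c,d[\,\},\qquad c,d\in{\mathbb Q},\quad[c,d]\subset I^{(\tau)}.
\]
Fix such a $\tau$ and any $\xi\in I^{(\tau)}$. The functions $u(\tau+ht,\xi+hx)$ converge to some $U$ as in (\ref{U}), possibly constant. By (\ref{lip}), the convergence holds in $\L^1_{loc}(\R)$ for each fixed $t$. Taking $t=0$ shows that $u^\pm=u(\tau,\xi\pm)$. By {\bf (A2)} and {\bf (S3)}, $U$ is a semigroup trajectory. Taking $t=1$, and using {\bf (S2)} to compare $S_h\tilde u(\tau)$ with $U$, we obtain
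\begin{equation}\label{near}
\int_{\xi-\Lambda h}^{\xi+\Lambda h}|u(\tau+h)-S_h\tilde u(\tau)|\,dx=o(h).
\end{equation}
Moreover, by lower semicontinuity,
\begin{equation}\label{lsc}
\liminf_{h\to0+}\tv\{u(\tau+h);\,]\xi-\Lambda h,\xi+\Lambda h[\,\}\ge j(\xi)\doteq|u(\tau,\xi+)-u(\tau,\xi-)|.
\end{equation}

\step3 Given $\ve>0$, choose $\alpha=\xi_0<\dots<\xi_m=\beta$, with $m\le1+\delta_1/\ve$, so that $u(\tau)$ has variation $\le\ve$ on each $J_i=\,]\xi_{i-1},\xi_i[\,$. Fix $i$, and take rationals $c<\xi_{i-1}$, $d>\xi_i$ with
\[
V_{cd}(\tau)\le2\ve+j(\xi_{i-1})+j(\xi_i).
\]
Subtracting the lower bounds (\ref{lsc}) at the two endpoints gives
\[
\tv\{u(\tau+h);J_i^{(h)}\}\le2\ve+|V_{cd}(\tau+h)-V_{cd}(\tau)|+o(1).
\]
Let $z(h)$ denote either $u(\tau+h)$ or $S_h\tilde u(\tau)$, and set $V(h)=\tv\{z(h);J_i^{(h)}\}$. The Lebesgue point property in the first case, and (\ref{tvloc}) in the second, yield
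\begin{equation}\label{V2}
\limsup_{h\to0+}\frac1h\int_0^hV(s)^2\,ds\le4L^2\ve^2.
\end{equation}
Let $u^*$ be the mean of $u(\tau)$ over the middle third of $J_i$, and put $A=Df(u^*)$. The mean of $z(s)$ over the same interval tends to $u^*$ as $s\to0$. Hence $|z(s)-u^*|\le V(s)+o(1)$ on $J_i^{(s)}$, and
\[
\tv\{f(z(s))-Az(s);J_i^{(s)}\}\le C\big(V(s)+o(1)\big)V(s),
\]
where $C$ depends only on $f$ and $B$. Let $z^\flat$ solve $z^\flat_t+Az^\flat_x=0$ with datum $\tilde u(\tau)$. Integrating $z_t+Az_x=-(f(z)-Az)_x$ along the characteristics of $A$, and using (\ref{V2}), we get
\[
\limsup_{h\to0+}\frac1h\|z(h)-z^\flat(h)\|_{\L^1(J_i^{(h)})}\le C'\ve^2 .
\]
The function $z^\flat$ is the same for both choices of $z$. Summing over $i$ and using (\ref{near}) at each $\xi_i$, we bound the left side of (\ref{oh}) by $2C'm\ve^2h+o(h)$. Since $m\ve^2\to0$ as $\ve\to0$, this proves (\ref{oh}) and {\bf (L1)}.

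\step4 Define $\|v\|_\ell=\sup_a\tv\{v;\,]a,a+\ell[\,\}$. Call $\tau\in[0,T[$ {\it regular} if there are $\ell,h_0>0$ such that $\|u(t)\|_\ell\le\delta_1$ for all $t\in[\tau,\tau+h_0]$.
\begin{itemize}
\item[{\bf (L2)}] {\it Suppose that all times in $[t_0,t_1[$ are regular. If $v\in\D$ equals $u(t_0)$ on an open interval $I$, possibly $I=\R$, then $u(t)=S_{t-t_0}v$ on $I^{(t-t_0)}$ for all $t\in[t_0,t_1]$.}
\end{itemize}
By continuity, there is a largest $s\le t_1$ such that the conclusion holds on $[t_0,s]$. Suppose $s<t_1$, and take $\ell,h_0$ from the regularity of $s$. For each interval $J\subset I^{(s-t_0)}$ of length $\le\ell$, {\bf (L1)} and {\bf (S2)} give
\[
u(s+h)=S_hE_Ju(s)=S_{s+h-t_0}v\qquad\hbox{on }J^{(h)},\quad 0\le h\le h_0.
\]
For $h<\ell/(2\Lambda)$ these intervals cover $I^{(s+h-t_0)}$. This contradicts the maximality of $s$.

\step5 Next we show that the initial time need not be assumed regular.
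\begin{itemize}
\item[{\bf (L3)}] {\it Suppose that all times in $]\tau,t_1[$ are regular, and that $\tv\{u(\tau);I\}\le\delta_0$ for a bounded open interval $I$. Let $v=E_Iu(\tau)$. Then $u(t)=S_{t-\tau}v$ on $I^{(t-\tau)}$ for all $t\in[\tau,t_1]$.}
\end{itemize}
Call an open interval $J\subset I$ {\it good} if $u(t)=S_{t-\tau}v$ on $J^{(t-\tau)}$ for all $t\in[\tau,t_1]$. We make two observations.

(a) {\it If $\tv\{u(s_k);J\}\le\delta_1$ along a sequence $s_k\downarrow\tau$, then $J$ is good.} Indeed, {\bf (L2)} gives $u(t)=S_{t-s_k}E_Ju(s_k)$ on $J^{(t-s_k)}$. Therefore
\[
\|u(t)-S_{t-s_k}v\|_{\L^1(J^{(t-s_k)})}\le L\|u(s_k)-u(\tau)\|_{\L^1(J)}\to0.
\]

(b) {\it If each point of $J$ lies in a good interval, then $J$ is good.} Indeed, let $J'$ be an open interval with closure in $J$. By compactness, $u(s)=S_{s-\tau}v$ on $J'$ for all $s>\tau$ close to $\tau$. Apply {\bf (L2)} from time $s$, then let $s\downarrow\tau$ and $J'\uparrow J$.

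By {\bf (A1)}, along some sequence $s_k\downarrow\tau$ the measures $|D_xu(s_k)|$ converge weakly to a finite measure $\mu$. The set $P$ of atoms of $\mu$ with mass $\ge\delta_1$ is finite. Each point of $I\setminus P$ lies inside a compact interval of $\mu$-measure $<\delta_1$, and so lies in a good interval by (a). By (b), the components of $I\setminus P$ are good.

Now let $\xi\in I\cap P$, and let $J$ be an open interval containing $\xi$ whose closure lies in $I$ and contains no other point of $P$. For small $h$ we have just proved that $u(\tau+h)=S_hv$ on $J\setminus[\xi-\Lambda h,\xi+\Lambda h]$. Hence
\[
\tv\{u(\tau+h);J\}\le L\delta_0+\tv\{u(\tau+h);\,]\xi-2\Lambda h,\xi+2\Lambda h[\,\}.
\]
By (\ref{conc}), the right side is $\le(L+1)\delta_0=\delta_1$ along some sequence $h\downarrow0$. So $J$ is good by (a), and $I$ is good by (b).

\step6 We claim that every time in $[0,T[$ is regular. Otherwise, let ${\cal B}\ne\emptyset$ be the set of non-regular times, and let $\Sigma$ be its closure in $[0,T[\,$. The sets
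\[
F_k=\{t\in[0,T[\,;\ \|u(t)\|_{1/k}\le\delta_0\}
\]
are relatively closed. They cover $[0,T[\,$, because each $|D_xu(t)|$ is a finite measure whose atoms have mass $<\delta_0$. By Baire's theorem there are $k$ and an open interval $G$ with $\emptyset\ne G\cap\Sigma\subset F_k$.

Choose $\tau^*\in G\cap{\cal B}$, and $0<h_0\le1/(4k\Lambda)$ with $[\tau^*,\tau^*+h_0]\subset G\cap[0,T[\,$. Given $t$ in this interval, let $\tau=\max(\Sigma\cap[\tau^*,t])$. Then $\tau\in F_k$, and all times in $]\tau,t[$ are regular. Applying {\bf (L3)} and (\ref{tvloc}) to all intervals of length $1/k$, we find
\[
\|u(t)\|_{1/(2k)}\le L\delta_0\le\delta_1 .
\]
Thus $\tau^*$ is regular, a contradiction.

\step7 If $\bar u\in\D$, then {\bf (L2)} with $I=\R$ gives $u(t)=S_t\bar u$. In general, let $u,u'$ satisfy {\bf (A1)}--{\bf (A3)} with the same datum, and let $s$ be the largest time up to which they agree. If $s<T$, then $s$ is regular for both. Applying {\bf (L1)} on all intervals of a fixed small length shows that they agree beyond $s$. Hence $s=T$.
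\qed

\section{Construction of the non-unique solutions}

It suffices to treat $n=3$, since one can append decoupled linear equations with speeds $2,3,\dots$ and zero data. Below, $B_r\subset\R^3$ is the ball of radius $r$ about the origin, and $[\,\cdot\,]$ denotes the right value minus the left value across a jump.

\step1 We use systems in Godunov's symmetric form \cite{God}:
\begin{equation}\label{sym}
\partial_t\nabla\phi(V)+\partial_x\nabla\psi(V)=0,\qquad V=(w,p,v)\in\R^3 .
\end{equation}
The potentials will be compactly supported, $\C^4$-small perturbations of
\[
\phi_0=\tfrac12|V|^2,\qquad\psi_0=pv .
\]
Then $u=\nabla\phi(V)$ is a global change of variables, and the flux $f(u)=\nabla\psi(V)$ is strictly hyperbolic, with speeds close to $-1,0,1$. The function $\eta=V\cdot u-\phi$ is a uniformly convex entropy, with flux $q=V\cdot f-\psi$. A jump with speed $s$ satisfies the Rankine--Hugoniot equations exactly when $\nabla(\psi-s\phi)$ has the same value $Y$ on both sides. In that case its entropy production is
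\begin{equation}\label{prod}
[q]-s[\eta]=Y\cdot[V]-[\psi-s\phi].
\end{equation}

Let $l_1,l_2,l_3$ be unit eigenvectors of $D^2\psi_0$. Let $r_i(u^-,u)$ be the $i$-th eigenvector of the average of $Df$ over the segment $[u^-,u]$, normalized by $l_i\cdot r_i=1$. For $|\sigma|\le20$, the equation $u=u^-+\sigma r_i(u^-,u)$ is solved by a contraction, and defines the shock curve $u=H_i(\sigma)$. Both $r_i$ and $H_i'$ are close to $l_i$. Every Rankine--Hugoniot jump of size $\le20$ lies on one of these curves, with $\sigma=l_i\cdot[u]$.

Call a Rankine--Hugoniot jump $u^+=H_i(\bar\sigma)$ {\it strict} if its entropy production is negative and, for some $c>0$,
\begin{equation}\label{strict}
\lambda_i(\theta\bar\sigma)-\lambda_i(\bar\sigma)\ge c(1-\theta)\qquad\hbox{for all }\theta\in[0,1].
\end{equation}
The function $\lambda_i(\cdot)$ depends continuously, in $\C^1$, on $u^-$ and on $\phi,\psi\in\C^4$. Consequently, a Rankine--Hugoniot jump is strict whenever its states and potentials are close enough to those of a strict jump.

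Most of the work goes into the following claim.
\begin{itemize}
\item[{\bf (P)}] {\it For every $k\ge4$ there are smooth potentials, equal to $\phi_0,\psi_0$ outside $B_9$ and arbitrarily close to them in $\C^k$, with the following property. For some Riemann datum, (\ref{sym}) has uncountably many piecewise constant solutions with finitely many values, all in $B_6$. Their shocks satisfy the Liu condition and the entropy inequality. The number of jumps at time $t$ is bounded uniformly in $t$, and at most three jump lines issue from any point with $t>0$.}
\end{itemize}

\step2 A {\it contact arc} with speed $s$ is a smooth embedded curve $\gamma:[0,1]\to B_6$ along which $\nabla(\psi-s\phi)$ is constant. We regard $\gamma(0)$ as the left state and $\gamma(1)$ as the right state. Suppose that $\chi\in\C^\infty_c(\R^3)$ satisfies, for some $c>0$,
\begin{equation}\label{chi}
\nabla\chi(\gamma(0))=\nabla\chi(\gamma(1))=0,\qquad\frac d{d\theta}\chi(\gamma(\theta))\ge c\,\theta(1-\theta).
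\end{equation}
We show that, for small $\mu>0$, the jump from $\gamma(0)$ to $\gamma(1)$ with speed $s$ is strict for the potentials $\phi,\ \psi+\mu\chi$.

The Rankine--Hugoniot equations are unchanged. Since $\psi-s\phi$ has constant gradient along $\gamma$, formula (\ref{prod}) gives the entropy production $-\mu[\chi]<0$.

To check (\ref{strict}), set $u(\theta)=\nabla\phi(\gamma(\theta))$. For $\mu=0$ we have $u(\theta)=H_i(\sigma(\theta))$ for some $i$, with $\sigma(0)=0$ and $\sigma'\neq0$. Let $V(\theta,\mu)$ and $s(\theta,\mu)$ be the state and speed with parameter $\sigma(\theta)$ on the perturbed shock curve. They are smooth, and $s(\theta,0)=s(1,\mu)=s$. Differentiating the Rankine--Hugoniot equations in $\mu$ at $\mu=0$ gives
\[
D^2(\psi-s\phi)(\gamma)\,\partial_\mu V+\nabla\chi(\gamma)=\partial_\mu s\,\big(u(\theta)-u(0)\big).
\]
The vector $\gamma'$ lies in the kernel of the symmetric matrix $D^2(\psi-s\phi)(\gamma)$. Therefore
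\[
\partial_\mu s(\theta,0)=\frac{\gamma'\cdot\nabla\chi(\gamma)}{\gamma'\cdot(u(\theta)-u(0))}\ge c'(1-\theta).
\]
Here we used that the denominator equals $\sigma\sigma'\,\big((D^2\phi)^{-1}H_i'\big)\cdot r_i$, which is positive and comparable to $\theta$. Since $s(\theta,\mu)-s$ vanishes for $\mu=0$ and for $\theta=1$, it equals $\mu(1-\theta)$ times a smooth function, and this function is $\ge c'$ at $\mu=0$. This proves (\ref{strict}) for small $\mu>0$.

\step3 We now define a first system. Fix a smooth even function $\zeta$ equal to $-1$ near $[1,2]$, to $0$ near $3$, and to $1$ near $[4,5]$. Fix a smooth odd function $\beta$ with $\beta(w)=1$ for $w\ge1/2$. Given $\nu>0$ and an integer $N\ge 2$, set
\[
\kappa=e^{-N\nu},\qquad Z(w)=e^{\nu\zeta(w)},\qquad y=v-\kappa^2\beta(w)\,p .
\]
On $B_8$ define
\begin{equation}\label{pot}
\phi=\frac12\Big(w^2+\frac{p^2}{Z}+Zy^2\Big),\qquad\psi=py+\kappa^2\beta(w),
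\end{equation}
and use a fixed radial cutoff to join these to $\phi_0,\psi_0$ outside $B_9$. Taking $\nu$ small, and then $N$ so large that $\kappa\le\nu$, we make $\phi,\psi$ as close to $\phi_0,\psi_0$ in $\C^k$ as we wish. From now on $\nu$ and $N$ are fixed.

We label states by the coordinates $(w,p,y)$, while gradients are always taken with respect to $(w,p,v)$. The reflection $R(w,p,y)=(-w,p,-y)$ is also linear in $V$, and satisfies $\phi\circ R=\phi$, $\psi\circ R=-\psi$. Hence $V(t,x)\mapsto RV(t,-x)$ maps solutions to solutions. For $w>1/2$ one has
\begin{equation}\label{grad}
\nabla\psi=(0,\ y-\kappa^2p,\ p),\qquad
\nabla\phi=(w,\ p/Z-\kappa^2Zy,\ Zy),
\end{equation}
the second formula being valid where $Z$ is locally constant. This gives three kinds of contact arcs.
\begin{itemize}
\item[(a)] Segments in $\{w>1/2\}$ with $(p,y)$ constant. They have speed $0$.
\item[(b)] Segments in a plane $w=\hbox{const}>1/2$ near which $Z$ is constant, with $[p]=sZ[y]$ and $s=\pm1$. They have speed $s$.
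\item[(c)] The two curves $w\mapsto(w,\pm1,\pm\kappa^2\beta(w))$. They have speed $0$. Indeed, $\psi=pv-\kappa^2\beta(w)(p^2-1)$, and on these curves $v=2\kappa^2\beta p$, so that $\nabla\psi=(0,0,\pm1)$.
\end{itemize}

\step4 Next we construct a time-periodic solution. Choose numbers $2>a_1>\dots>a_N>1$, and put
\[
w_j=3-(-1)^ja_j\quad(1\le j\le N),\qquad w_{N+1}=3 .
\]
Thus $Z(w_j)=e^{\nu}$ for odd $j\le N$, and $Z(w_j)=e^{-\nu}$ for even $j\le N$. For $0\le j\le N$ define
\[
z_j=(p_j,y_j)=\begin{cases}(e^{-j\nu},\ \kappa^2e^{j\nu})& j\hbox{ even},\\ (\kappa^2e^{j\nu},\ e^{-j\nu})& j\hbox{ odd}.\end{cases}
\]
Then $z_0=(1,\kappa^2)$, $z_N=(\kappa,\kappa)$, and $|z_j|_\infty=e^{-j\nu}$. Moreover,
\begin{equation}\label{rec}
p_j=Z(w_j)\,y_{j-1},\qquad p_{j-1}=Z(w_j)\,y_j\qquad(1\le j\le N).
\end{equation}

Triangulate the strip $|x|\le N$ of the $(t,x)$ plane. The vertices are the integer points $(m,j)$ with $m\equiv j$ mod $2$, and the edges have speeds $0,\pm1$. Each triangle in the layer $j-1<x<j$, $1\le j\le N$, has one side of the form
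\[
\{x=i,\ \ i+2h\le t\le i+2h+2\},\qquad i\in\{j-1,j\},\quad h\in{\mathbb Z}.
\]
On this triangle we set $V=(w_j,(-1)^hz_i)$. For $x>N$ and $2h<t-x<2h+2$ we set $V=(3,(-1)^hz_N)$. Finally, we define $V(t,-x)=RV(t,x)$.

Across an edge with speed $1$ in the $j$-th layer, the jump of $(p,y)$ is $\pm(z_j+z_{j-1})$. Across an edge with speed $-1$, it is $\pm(z_j-z_{j-1})$. By (\ref{rec}), these are contact arcs of type (b). The jumps on the lines $x=1,\dots,N$ are of type (a), and those on $x=0$ are of type (c). The jumps in $x>N$ are of type (b), with speed $1$. So $V$ is a weak solution, with period $4$ in time. Inside the strip it takes $8N$ distinct values, which we denote by $V_\alpha$. All values lie in $B_6$.

\step5 We now make all jumps in the closed strip strict. Let
\[
\Gamma=\{(3,a,a)\,;\ |a|\le3\kappa\}.
\]
We first check that the contact arcs of these jumps, together with $\Gamma$ and $R\Gamma$, meet only at the states of the solution. By symmetry, and since only the two disjoint arcs of type (c) enter the region $|w|<1$, we may assume $w\ge1$.

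The arcs of type (b) in the $j$-th layer are the sides of a parallelogram $Q_j$, with vertices $(w_j,\pm z_{j-1})$ and $(w_j,\pm z_j)$. The parallelograms and $\Gamma$ lie in distinct planes. The remaining arcs are the disjoint segments $T_i^\pm$, $0\le i\le N$, on which $(p,y)=\pm z_i$. Since the $a_j$ decrease, $T_i^\pm$ reaches the plane $w=w_j$ only if $j\ge i$. For $j=i$ and $j=i+1$ it ends there. For $i+2\le j\le N$ it misses $Q_j$, because $|z_i|_\infty>|z_{j-1}|_\infty>|z_j|_\infty$. For $i<N$ it misses $\Gamma$, because $p_i\ne y_i$.

Assign to the state $(w_j,\pm z_i)$ the number $c_\alpha=i+j$, and to its reflection the number $-(i+j)$. Assign $2N+1$ to $\Gamma$ and $-(2N+1)$ to $R\Gamma$. These numbers increase from left to right across every jump in the closed strip.

Each $V_\alpha$ is an endpoint of exactly three arcs, which near $V_\alpha$ are segments with independent directions. In affine coordinates centered at $V_\alpha$, having these segments as axes, define
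\[
\chi=c_\alpha\pm\theta_1^2\pm\theta_2^2\pm\theta_3^2\qquad\hbox{near }V_\alpha .
\]
The sign is $+$ exactly when $V_\alpha$ is the left state of the corresponding jump. Next, fix a smooth concave function $g$ with $g(a)=0$ for $a\le2\kappa$ and $g(3\kappa)<0$. Define
\[
\chi=2N+1-(w-3)^2+2\int_0^{(p+y)/2}g(a)\,da\qquad\hbox{near }\Gamma,
\]
and $\chi=-\chi\circ R$ near $R\Gamma$. On each arc, the functions prescribed near the two ends can be joined by a function with positive derivative. Since the arcs are disjoint away from their ends, a partition of unity gives $\chi\in\C_c^\infty(B_8)$ that has the above form near $V_\alpha$, $\Gamma$ and $R\Gamma$, and satisfies (\ref{chi}) on every arc.

By step {\bf 2}, we can fix an arbitrarily small $\mu>0$ such that all jumps in the closed strip are strict for $\phi,\ \psi+\mu\chi$. We also require $\mu|g(3\kappa)|\le\kappa/2$. Setting $e=(1,0,0)$ and $d=(0,1-\kappa^2,1)$, at the point $(3,a,a)\in\Gamma$ we have
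\begin{equation}\label{line}
\nabla\phi=3e+a\,d,\qquad\nabla(\psi+\mu\chi)=\big(a+\mu g(a)\big)\,d .
\end{equation}

\step6 We now bend the strip into a sector. Since $V$ is a weak solution, there is a continuous function $W$ on the strip, affine on each triangle, with
\[
W_x=\nabla\phi(V),\qquad W_t=-\nabla\psi(V).
\]
Along $x=N$, the flux $\nabla\psi(V)$ takes the values $\pm\kappa d$ alternately. Therefore, for some vector $\overline W$,
\begin{equation}\label{Wb}
W(N+2h,N)=\overline W+(-1)^h\kappa\,d\qquad(h\in{\mathbb Z}).
\end{equation}
As $DW$ has period $4$ in time, (\ref{Wb}) shows that $W$ has period $4$ as well.

For small $\ve>0$, move each vertex $(m,j)$ to the point $e^{\ve m}(1/\ve,\,j)$, keeping the edges straight. This produces a triangulation of the sector $\{t>0,\ |x|\le\ve Nt\}$, invariant under dilation by $e^{4\ve}$. Let $W^\ve$ be affine on each new triangle, with value $e^{\ve m}W(m,j)$ at the image of $(m,j)$.

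The gradient of $W^\ve$ is invariant under this dilation. It thus takes a single value on all the triangles that carried a given state $V_\alpha$. We write this value as $W^\ve_x=u^\ve_\alpha$, $W^\ve_t=-f^\ve_\alpha$. After a translation by $(-1/\ve,0)$, each moved vertex converges to the original one as $\ve\to0$, and so does the value assigned to it. Hence
\[
u_\alpha^\ve\to\nabla\phi(V_\alpha),\qquad f_\alpha^\ve\to\nabla\psi(V_\alpha).
\]

Take cutoff functions $\omega_\alpha,\omega_+,\omega_-$, independent of $\ve$, with disjoint supports in $B_8$, and equal to $1$ near $V_\alpha$, $\Gamma$, $R\Gamma$, respectively. Define
\begin{align*}
\phi^\ve&=\phi+\sum_\alpha\omega_\alpha(V)\,\big(u^\ve_\alpha-\nabla\phi(V_\alpha)\big)\cdot V,\\
\psi^\ve&=\psi+\mu\chi+\sum_\alpha\omega_\alpha(V)\,\big(f^\ve_\alpha-\nabla\psi(V_\alpha)\big)\cdot V+\sum_\pm\omega_\pm(V)\,b_\pm\cdot V,
\end{align*}
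with vectors $b_\pm$ chosen below. Then $\nabla\phi^\ve(V_\alpha)=u_\alpha^\ve$ and $\nabla\psi^\ve(V_\alpha)=f^\ve_\alpha$. Give each new triangle its old state $V_\alpha$. Because $W^\ve$ is continuous, this defines a weak solution in the sector, for the potentials $\phi^\ve,\psi^\ve$.

Consider the ray $x=\ve Nt$. By (\ref{Wb}), between the images of $(N+2h,N)$ and $(N+2h+2,N)$, the inner value of $\ve Nu-f$ is
\[
\frac d{dt}W^\ve(t,\ve Nt)=\ve\overline W-(-1)^h\kappa\,\ve\coth\ve\ d .
\]
By (\ref{line}), for an outer state $(3,a,a)$ with $|a|\le2\kappa$ the same quantity equals
\[
3\ve Ne-b_+-(1-\ve N)\,a\,d .
\]
The Rankine--Hugoniot equations therefore hold along the ray if we take
\begin{equation}\label{trace}
b_+=3\ve Ne-\ve\overline W,\qquad a=(-1)^h\kappa_\ve,\qquad\kappa_\ve\doteq\frac{\kappa\,\ve\coth\ve}{1-\ve N}.
\end{equation}
The same computation on $x=-\ve Nt$ determines $b_-$ and the outer states there.

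As $\ve\to0$, we have $b_\pm\to0$ and $\kappa_\ve\to\kappa$. Hence $\phi^\ve\to\phi$ and $\psi^\ve\to\psi+\mu\chi$ in $\C^k$. Only finitely many pairs of states occur as jumps in the closed sector. By steps {\bf 1} and {\bf 5}, all of them are strict when $\ve$ is small. We fix such an $\ve$, with $\ve N<1/2$ and $\kappa_\ve<2\kappa$.

\step7 It remains to extend the solution outside the sector, keeping the variation bounded. We treat $x>\ve Nt$, the other side being symmetric. By (\ref{line}), for functions with values $(3,a,a)\in\Gamma$ the system reduces to the scalar law
\begin{equation}\label{scalar}
a_t+\big(a+\mu g(a)\big)_x=0 .
\end{equation}
The segment $\Gamma$ is part of the $3$-shock curve through each of its points, and $\eta,q$ restrict to a convex entropy pair for (\ref{scalar}). Thus a shock that is admissible for (\ref{scalar}) satisfies both the Liu condition and the entropy inequality for the system.

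Let $A:\,]0,\infty[\,\to\{\pm\kappa_\ve\}$ be the function for which $a=A(t-x)$ has the trace (\ref{trace}) on $x=\ve Nt$. It satisfies $A(e^{4\ve}s)=A(s)$. Define $s(t)$ by
\[
\int_0^{s(t)}\big(3\kappa-A(r)\big)\,dr=\mu|g(3\kappa)|\,t .
\]
Since $\kappa\le3\kappa-A\le5\kappa$, we have $c\le s'\le1/2$ for some $c>0$. Set
\[
a(t,x)=\begin{cases}A(t-x)&\ve Nt<x<t-s(t),\\ 3\kappa& x>t-s(t).\end{cases}
\]
The jumps of $A(t-x)$ are contact discontinuities, because $g=0$ on $[-2\kappa,2\kappa]$. The curve $x=t-s(t)$ has speed $1+\mu g(3\kappa)/(3\kappa-A)$, which is the Rankine--Hugoniot speed. This shock is admissible, since the flux is concave and the jump is upward.

At time $t$, the remaining contacts correspond to jumps of $A$ in $[ct,t]$. Their number is bounded uniformly in $t$, and the same is true of the jumps in the sector. At most three jump lines issue from any point with $t>0$.

The resulting solution $V^\ve$ is bounded, and equals $(3,3\kappa,3\kappa)$ for $x>t$ and $R(3,3\kappa,3\kappa)$ for $x<-t$. It therefore attains this Riemann datum in $\L^1_{loc}$. The rescaled functions $V^\ve(\lambda t,\lambda x)$ solve the same problem. Next to the line $x=0$, the component $p$ is a square wave in $\log t$ with least period $4\ve$. Hence these solutions are pairwise distinct for $1\le\lambda<e^{4\ve}$. This proves {\bf (P)}.

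\step8 Finally, we combine all scales in a single system. For $k\ge4$ let $P_k=2^{-k}e$ and $\rho_k=2^{-k}/100$. The balls $P_k+\rho_kB_{10}$ are disjoint. Choose $\phi_k,\psi_k$ as in {\bf (P)}, within $c_0\rho_k^{k}$ of $\phi_0,\psi_0$ in $\C^k$, where $c_0$ is a small constant. Define
\[
\phi(V)=\phi_0(V)+\sum_{k\ge4}\rho_k^2\,(\phi_k-\phi_0)\Big(\frac{V-P_k}{\rho_k}\Big),
\]
and define $\psi$ in the same way. Both series converge in every $\C^m$, and their sums are small in $\C^4$. By step {\bf 1}, we obtain a smooth, strictly hyperbolic system with a uniformly convex entropy.

Since $\phi_0$ and $\psi_0$ are quadratic, for $V'\in B_{10}$ the functions $\phi(P_k+\rho_kV')$ and $\psi(P_k+\rho_kV')$ differ from $\rho_k^2\phi_k(V')$ and $\rho_k^2\psi_k(V')$ by affine functions. The map $V'\mapsto P_k+\rho_kV'$ therefore carries the solutions in {\bf (P)} to solutions of the new system, and preserves the sign of (\ref{prod}). It also preserves the Liu condition. Indeed, a shock curve joining two states of $B_6$ is close to a segment and so stays in $B_{10}$.

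The values of these solutions tend to $0$ as $k\to\infty$. Taking $k$ large gives (i) and (ii). At any point other than the origin, the jump in {\bf (A3)} is at most $2\delta$ and the limit in (\ref{conc}) is at most $6\delta$. This gives (iii) as soon as $6\delta<\delta_0$.
\qed

\end{document}
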